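\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\BG}{BG}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\MCP}{MCP}
\DeclareMathOperator{\pr}{pr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title[Bishop-Gromov and curvature-dimension]{Bishop-Gromov and
curvature-dimension conditions for non-collapsed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
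We compare the infinitesimal Bishop-Gromov condition $\MCP(K,n)$ with the
curvature-dimension condition $\CD(K,n)$ on metric spaces carrying the
$n$-dimensional Hausdorff measure. We prove that they are equivalent if the
tangent norms are $2$-uniformly convex and smooth. No inner product, sectional
curvature bound or non-branching property is assumed. We also prove that they
are not equivalent in general. For $n\ge3$, every $n$-dimensional normed space
whose unit ball has a facet contains a compact domain which satisfies
$\MCP(0,n)$ and no curvature-dimension condition.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper asks how much of a lower Ricci curvature bound on a singular space is
captured by volume comparison. Kuwae-Shioya \cite{KS} proposed the infinitesimal
Bishop-Gromov condition as a definition of such a bound for Alexandrov spaces,
and derived from it a Laplacian comparison theorem and a topological splitting
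theorem. The condition controls only the contraction of a set to a point. The
curvature-dimension condition $\CD(K,N)$ of Lott-Villani \cite{LV} and Sturm
\cite{St} controls the transport between any two measures, and the sharp
geometric inequalities rest on it. Our purpose is to show that the first
condition implies the second for a large class of Finsler-type metric spaces,
and that it does not for all of them.

We first fix the setting. Let $n\ge2$ be an integer. By a \emph{non-collapsed
space} we mean a complete separable geodesic space $X$ whose $n$-dimensional
Hausdorff measure $m$ is positive and finite on balls. Geodesics are minimal and
of constant speed. We write $e_t(\gamma):=\gamma_t$, and $\ell=\ell(\gamma)$ for
the length. For $\kappa\in\R$, let $s_\kappa$ solve $s_\kappa''+\kappa
s_\kappa=0$, $s_\kappa(0)=0$, $s_\kappa'(0)=1$.

{\bf Condition $\BG(\kappa)$:} Let $p\in X$, and let $A$ be a Borel set with
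$0<m(A)<\infty$, contained in $B(p,\pi/\sqrt\kappa)$ if $\kappa>0$. Then there
is a measure $\Pi$ on the geodesics $\gamma:[0,1]\to X$ from $p$ such that
$(e_1)_*\Pi=m|_A$ and
\[
(e_t)_*\Bigl(\frac{t\,s_\kappa(t\ell)^{n-1}}{s_\kappa(\ell)^{n-1}}\,\Pi\Bigr)
\le m\qquad\text{for all $t\in[0,1]$.}
\]

This is Ohta's measure contraction property $\MCP(K,n)$ with $K=(n-1)\kappa$
\cite{Oh}. For Alexandrov spaces it is the condition of \cite{KS}. It follows
from $\CD(K,n)$ \cite{Ra}. On a smooth Riemannian $n$-manifold both conditions
mean $\mathrm{Ric}\ge K$, as one sees from Jacobi fields \cite{Oh,St}, and
Alexandrov spaces of curvature $\ge\kappa$ satisfy both \cite{Pe,ZZ}. In the
examples known to us which separate $\MCP(K,N)$ from $\CD(K,N)$, the number $N$
exceeds the Hausdorff dimension; see \cite[Remark 5.6]{St} and \cite{Ju,KR}.
Non-collapsed spaces with $\BG(\kappa)$ have recently been studied by
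Magnabosco-Mondino-Rossi \cite{MMR}, by Fujioka-Tashiro \cite{FT} under Busemann
convexity, and by Li \cite{Li}, who proved that they are always $n$-rectifiable.
Such a space therefore has an $n$-dimensional normed tangent space
$(T_y,|\cdot|)$ at a.e.~point $y$; see \S\ref{ssec:rect}.

We call $X$ \emph{uniformly elliptic} if there is $\Lambda\ge1$ such that, for
a.e.~$y$ and all $v,w\in T_y$,
\begin{equation}\label{eq:UE}
|v|^2+\Lambda^{-1}|w|^2\le\frac{|v+w|^2+|v-w|^2}{2}\le|v|^2+\Lambda|w|^2 .
\end{equation}
Compact reversible Finsler manifolds have this property. In general the norms
need not be $C^2$, and they depend only measurably on $y$. Our main result is
the following.

\begin{thm}[Equivalence Theorem]\label{thm:main}
Let $X$ be a non-collapsed space of dimension $n\ge2$ with $\BG(\kappa)$. If $X$
is uniformly elliptic, then it is essentially non-branching and satisfies
$\CD((n-1)\kappa,n)$.
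\end{thm}

By \cite{St,CMo}, the sharp inequalities of Ricci geometry thus follow from
volume comparison alone. For example, we have

\begin{cor}\label{cor:ineq}
Let $X$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item If $\kappa=0$, the set $A_t$ of $t$-intermediate points of two compact
sets $A_0,A_1$ of positive measure satisfies
\[
m(A_t)^{1/n}\ge(1-t)\,m(A_0)^{1/n}+t\,m(A_1)^{1/n}.
\]
\item If $\kappa=1$, the L\'evy-Gromov inequality holds. That is, the
isoperimetric profile of $(X,m/m(X))$ is bounded below by that of the unit
sphere $(S^n,\vol/\vol(S^n))$.
\end{enumerate}
\end{cor}

Every convex body in an $n$-dimensional normed space satisfies $\CD(0,n)$, so
one might expect \eqref{eq:UE} to be a technical assumption. Our second result
shows that it cannot be dropped. A \emph{facet} of a convex body in $\R^n$ is a
face of dimension $n-1$.

\begin{thm}[Non-equivalence Theorem]\label{thm:counter}
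Let $n\ge3$, and let $\|\cdot\|$ be a norm on $\R^n$ whose unit ball has a
facet. There is a compact set $\Omega\subset\R^n$ which, with the distance
$\|x-y\|$, is a non-collapsed space with $\BG(0)$, but satisfies $\CD(K,N)$ for
no $K\in\R$ and no $N\in(1,\infty]$.
\end{thm}

The norm may be $\ell^1$ or $\ell^\infty$, and it may also be $C^\infty$ away
from the origin. The sharp spectral gap estimate fails too for domains of this
kind (Remark \ref{rem:gap}).

We do not know what happens between the two theorems. The open cases include
tangent norms $\ell^p$ with $1<p<\infty$, $p\neq2$, and arbitrary tangent norms
when $n=2$.

\begin{rem}
Alexandrov spaces satisfy \eqref{eq:UE} with $\Lambda=1$. In that special case,
Theorem \ref{thm:main} and Gigli's theorem \cite{Gi:split} make the splitting of
\cite{KS} isometric. Our concern is the general case, where neither a linear
Laplacian nor a heat kernel is attached to the metric.
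\end{rem}

We outline the proof of Theorem \ref{thm:main} for $\kappa=0$. If $\rho_t$ are
the densities along an optimal transport, we have to show that
$u(t):=\rho_t(\gamma_t)^{-1/n}$ is concave, that is,
$u(s)\le u(t)-(t-s)u'(t)$. This is a sharp estimate of
Alexandrov-Bakelman-Pucci type for the contact points of the Kantorovich
potential with squared distance functions. Such estimates are usually deduced
from a Ricci bound or a curvature-dimension condition \cite{Ca,WZ,Ha}. We prove
one directly from $\BG(\kappa)$ (Theorem \ref{thm:contact}) and argue in the
opposite direction.

To do so, we measure in two ways the set of pairs $(x,y)$ for which the geodesic
from $x$ reaches $y$ with nearly the velocity of the transport. For fixed $y$
there are few such $x$, because $\BG(\kappa)$ makes the logarithm map at $y$
expand volume. For fixed $x$ there are many such $y$. This follows from the
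Laplacian comparison and the Euclidean logarithmic Sobolev inequality on the
tangent space, which replaces the arithmetic-geometric mean inequality for a
Hessian. The Gaussian constants in the two estimates cancel exactly.

Section \ref{sec:prelim} collects facts on rectifiable spaces and optimal
transport, and \S\ref{sec:BG} the consequences of $\BG(\kappa)$ that we use. We
prove the contact estimate in \S\ref{sec:contact} and Theorem \ref{thm:main} in
\S\ref{sec:CD}. Theorem \ref{thm:counter} is proved in \S\ref{sec:counter},
which can be read independently.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Until the end of \S\ref{sec:CD}, $X$ is as in Theorem \ref{thm:main}. By
\cite{Oh}, it satisfies the Bishop-Gromov inequality and $\BG(\kappa')$ for all
$\kappa'\le\kappa$. It is proper, and its diameter is at most $\pi/\sqrt\kappa$
if $\kappa>0$. Constants $C$ may depend on $X$ and on the bounded part of $X$
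under consideration. The symbol $\theta(\delta)$ denotes a quantity tending to
$0$ with $\delta$. We set
\[
\psi_x:=\frac{d(x,\cdot)^2}{2},\quad
\alpha(r):=1+(n-1)\frac{r\,s_\kappa'(r)}{s_\kappa(r)},\quad
\beta(r):=\Bigl(\frac{s_\kappa(r)}{r}\Bigr)^{n-1}.
\]
In estimates with an unspecified constant we replace $\kappa$ by
$\min\{\kappa,0\}$, so that no restriction on distances is needed.

\subsection{Rectifiable spaces and their calculus}\label{ssec:rect}
Since $m$ has finite upper $n$-density a.e., $X$ is $n$-rectifiable by
\cite[Theorem 1]{Li}.

\begin{fact}[Kirchheim \cite{Ki}]\label{fact:chart}
Up to a null set, $X$ is a countable disjoint union of compact sets $E$, each
with a Lipschitz map $\Phi:X\to\R^n$, called a chart, which is bi-Lipschitz on
$E$. For a.e.~$y\in E$ there is a normed space $T_y=(\R^n,|\cdot|_y)$ such that
\begin{equation}\label{eq:chart}
d(z,z')=|\Phi(z)-\Phi(z')|_y+o\bigl(d(y,z)+d(y,z')\bigr)\qquad(z,z'\to y).
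\end{equation}
If $m_y=j(y)\,dz$ is the Hausdorff measure of $T_y$, then $\Phi_*(m|_E)$ has
density $j\circ\Phi^{-1}$ on $\Phi(E)$.
\end{fact}

Formula \eqref{eq:chart} holds at first for $z,z'\in E$. It extends to
$z,z'\in X$ because $m$ is locally doubling, so that $d(z,E)=o(d(z,y))$ at a
density point $y$ of $E$. For the same reason, Rademacher's theorem gives every
locally Lipschitz $f$ a differential $df\in T_y^*$ at a.e.~$y$:
\[
f(z)=f(y)+df(\Phi(z)-\Phi(y))+o(d(y,z)).
\]
The dual norm $|df|$ is the pointwise Lipschitz constant of $f$. Put
$\Phi_r:=(\Phi-\Phi(y))/r$. By the Lebesgue theorem, for a.e.~$y$ and all $R$,
the measures $(\Phi_r)_*(r^{-n}m|_{B(y,Rr)})$ converge weakly to the restriction
of $m_y$ to the $R$-ball as $r\to0$.

The dual norms also satisfy \eqref{eq:UE} \cite{BCL}. Hence $H_y(p):=|p|^2/2$ is
$C^{1,1}$ on $T_y^*$, and the vector $\xi=DH_y(p+q)-DH_y(p)\in T_y$ satisfies
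\begin{equation}\label{eq:mono}
q(\xi)\ge\Lambda^{-1}|q|^2,\qquad|\xi|\le\Lambda|q|.
\end{equation}
We call $p$ \emph{regular} if $DH_y$ is differentiable at $p$ with symmetric
derivative. Lebesgue-almost every $p\in T_y^*$ is regular.

\begin{defn}[Gradient, Divergence]
We set $\nabla f:=DH_y(df)$. This is the unique $v\in T_y$ with $|v|=|df|$ and
$df(v)=|df|^2$. For a vector field $V$ and a function $c$, we write
$\divv V\le c$ on an open set $U$ if $-\int d\eta(V)\,dm\le\int c\,\eta\,dm$ for
all Lipschitz $\eta\ge0$ with compact support in $U$.
\end{defn}

The gradient is odd and homogeneous in $f$, but not additive. By a
\emph{potential} we mean a function
\begin{equation}\label{eq:pot}
f=\min_{z\in Z}\bigl(\psi_z/T+g(z)\bigr),
\end{equation}
where $T>0$, $Z\subset X$ is compact and $g$ is continuous on $Z$.

\begin{lem}\label{lem:vel}
Let the potential \eqref{eq:pot} be differentiable at $y$. Let $z$ realize the
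minimum at $y$, and let $\gamma:[0,T]\to X$ be a geodesic from $y$ to $z$. Then
$|df|(y)=d(y,z)/T$ and $\Phi_t(\gamma_t)\to-\nabla f(y)$ as $t\to0$.
\end{lem}

\begin{proof}
Put $l:=d(y,z)/T$. The inequality $f-f(y)\le(\psi_z-\psi_z(y))/T$ gives
$|df|\le l$. It also shows that any limit point $v$ of $\Phi_t(\gamma_t)$
satisfies $df(v)\le-l^2$. Since $|v|=l$ by \eqref{eq:chart}, we get $|df|=l$ and
$v=-\nabla f$.
\end{proof}

\subsection{Optimal transport}
An \emph{optimal plan} is a probability measure $\Pi$ on geodesics such that
$(e_0,e_1)_*\Pi$ is an optimal coupling for the cost $d^2$. We write
$\mu_t:=(e_t)_*\Pi$. The space is \emph{essentially non-branching} if every
optimal plan with $\mu_0,\mu_1\ll m$ is concentrated on a set of geodesics no
two of which agree on an initial interval.

\begin{fact}[\cite{BS,CMi,LiZ}]\label{fact:CD}
Let $X$ be essentially non-branching. Assume that any compactly supported
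probability measures $\mu_0,\mu_1\ll m$ are joined by an optimal plan $\Pi$ with
$\mu_t=\rho_tm$ such that $u_t:=\rho_t(\gamma_t)^{-1/n}$ satisfies, for each $t$
and $\Pi$-a.e.~$\gamma$,
\begin{equation}\label{eq:CDstar}
u_t\ge\frac{s_k(1-t)}{s_k(1)}\,u_0+\frac{s_k(t)}{s_k(1)}\,u_1,
\qquad k:=\frac{K\ell(\gamma)^2}{n}.
\end{equation}
Then $X$ satisfies $\CD(K,n)$.
\end{fact}

Indeed, \eqref{eq:CDstar} is the pointwise form of the reduced condition
$\CD^*(K,n)$ of \cite{BS}. It implies $\CD(K,n)$ by Cavalletti-Milman
\cite{CMi}, whose theorem is extended to locally finite measures in \cite{LiZ}.

\section{Condition $\BG(\kappa)$}\label{sec:BG}

In this section we derive a Poincar\'e inequality, a Laplacian comparison and a
Bishop inequality. A Poincar\'e inequality with a large exponent holds on all
$\MCP$ spaces \cite{EB}. In the non-collapsed case one obtains the exponent one.

\begin{lem}\label{lem:PI}
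For the balls $B=B(o,r)$ in a bounded part of $X$, with $r$ bounded, we have
$r^n/C\le m(B)\le Cr^n$. Moreover, every Lipschitz $f$ with mean $f_B$ on $B$
satisfies
\[
\int_B|f-f_B|\,dm\le Cr\int_{B(o,3r)}|df|\,dm .
\]
\end{lem}

\begin{proof}
The Bishop-Gromov inequality gives the lower volume bound. It gives the upper
bound at the points of density at most one, and these are dense.

Put $I_y(r):=r^{-n}\int_{B(y,r)}|f-f(y)|\,dm$ and apply $\BG(\kappa)$ with $p=y$
and $A=B(y,r)$. Splitting each geodesic at time $1/2$, we obtain
\[
I_y(r)\le(1+Cr^2)\,I_y(r/2)+Cr^{1-n}\int_{B(y,r)}|df|\,dm .
\]
Since $I_y(r)\to0$ as $r\to0$, iteration gives
$I_y(2r)\le C\sum_{i\ge0}r_i^{1-n}\int_{B(y,r_i)}|df|\,dm$ with $r_i=2^{1-i}r$.
Integrate over $y\in B$ and use the volume bounds.
\end{proof}

Lemma \ref{lem:PI} makes the usual Sobolev theory available.

\begin{fact}[cf.~\cite{Ch,HK,BB}]\label{fact:Sob}
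\begin{enumerate}
\item The differential extends to a closed local operator on $W^{1,2}$
satisfying the chain and Leibniz rules. If $O$ is bounded and open and
$\bar O\ne X$, then $W_0^{1,2}(O)$ with the norm $\|d\phi\|_{L^2}$ is isomorphic
to a separable Hilbert space.
\item If $F\in W^{1,2}_{\rm loc}$, then outside a null set
$|F(y)-F(y')|\le C\,d(y,y')(M(y)+M(y'))$. Here $M$ is the maximal function of
$|dF|$ over radii at most $C\,d(y,y')$.
\item Let $0\le F\in W^{1,2}_{\rm loc}$, and let a vector field $V$ satisfy
$dF(V)\ge\Lambda^{-1}|dF|^2$, $|V|\le\Lambda|dF|$ and $\divv(-V)\le Lr^{-2}F$ on
$B(y,r)$. Then
\[
\operatorname*{ess\,sup}_{B(y,r/2)}F^2\le C_L\,r^{-n}\int_{B(y,r)}F^2\,dm .
\]
\end{enumerate}
\end{fact}

Statement (3) is Moser's estimate. Its proof uses only the Sobolev inequality on
balls and the energy inequalities obtained by testing with truncated powers of
$F$.

The first part of the next lemma is the Laplacian comparison of
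\cite{KS,Gi:diff}. We include a proof in our setting.

\begin{lem}[Laplacian Comparison]\label{lem:Lap}
\begin{enumerate}
\item We have $\divv\nabla\psi_x\le\alpha(d(x,\cdot))$ on $X$, or on
$B(x,\pi/\sqrt\kappa)$ if $\kappa>0$.
\item A potential \eqref{eq:pot} satisfies $\divv\nabla f\le C/T$ on each
bounded open set.
\end{enumerate}
\end{lem}

\begin{proof}
(1): For a test function $\eta\ge0$, apply $\BG(\kappa)$ with $p=x$ and
$A=\{\eta>0\}$. The function
\[
t\longmapsto\int\eta(\gamma_t)\,
\frac{t\,s_\kappa(t\ell)^{n-1}}{s_\kappa(\ell)^{n-1}}\,d\Pi
\]
is maximal at $t=1$. By Lemma \ref{lem:vel} and dominated convergence, its left
derivative there is $\int(d\eta(\nabla\psi_x)+\alpha\eta)\,dm$. This is
therefore non-negative.

(2): Suppose that $\divv\nabla f_i\le c$ for $i=1,2$, and put
$\chi:=\min\{1,(f_2-f_1)_+/\epsilon\}$. Test the two inequalities with
$\chi\eta$ and $(1-\chi)\eta$, add them, and discard the non-negative term
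$\eta\,d\chi(\nabla f_2-\nabla f_1)$. As $\epsilon\to0$ we get
$\divv\nabla\min\{f_1,f_2\}\le c$. So (2) holds for finite $Z$.

In general, take finite sets $Z_i$ increasing to a dense subset of $Z$. The
corresponding potentials $f_i$ are locally equi-Lipschitz and converge to $f$,
so $df_i\to df$ weakly in each chart. The minimizers for $f_i(y)$ accumulate
only at minimizers for $f(y)$, so $|df_i|\to|df|$ a.e.~by Lemma \ref{lem:vel}.
Uniform convexity gives $df_i\to df$ in $L^2_{\rm loc}$, and the inequality
passes to the limit.
\end{proof}

\begin{lem}[Bishop Inequality]\label{lem:Bishop}
The following holds for a.e.~$y$. Let $A$ be a bounded Borel set, contained in
$B(y,\pi/\sqrt\kappa)$ if $\kappa>0$, with $\beta(d(\cdot,y))\le b$ on $A$. Then
every Borel function $G\ge0$ on $T_y$ satisfies
\[
\int_AG(\nabla\psi_x(y))\,dm(x)\le b\int_{T_y}G\,dm_y .
\]
\end{lem}

\begin{proof}
By Fubini's theorem, for a.e.~$y$ the function $\psi_x$ is differentiable at $y$
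for a.e.~$x$. We may assume that $G$ is continuous with compact support. Let
$A\subset B(y,R)$ and apply $\BG(\kappa)$ with $p=y$. We have
\[
\int G(-\Phi_t(\gamma_t))
\Bigl(\frac{s_\kappa(t\ell)}{t\,s_\kappa(\ell)}\Bigr)^{n-1}d\Pi
\le t^{-n}\int_{B(y,Rt)}G(-\Phi_t)\,dm .
\]
As $t\to0$, the upper limit of the right-hand side is at most $\int G\,dm_y$. By
Lemma \ref{lem:vel}, the integrand on the left tends to
$G(\nabla\psi_{\gamma_1}(y))/\beta(\ell)$. Apply Fatou's lemma.
\end{proof}

\section{Contact Inequality}\label{sec:contact}

This section is devoted to the following estimate.

\begin{thm}[Contact Inequality]\label{thm:contact}
Let $f:X\to\R$ be locally Lipschitz and $\tau>0$. Let $\Gamma\subset X\times X$
be compact, with projections $A:=\pr_1\Gamma$ and $B:=\pr_2\Gamma$. Assume the
following for constants $a,b,c$.
\begin{enumerate}
\item For $(x,y)\in\Gamma$, the function $\psi_x/\tau+f$ attains its minimum
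over $X$ at $y$.
\item For $(x,y)\in\Gamma$ we have $\alpha(d(x,y))\le a$ and
$\beta(d(x,y))\le b$, and $d(x,y)<\pi/\sqrt\kappa$ if $\kappa>0$.
\item $\divv\nabla f\le c_1$ on a neighborhood of $B$, where $c_1$ is a bounded
Borel function with $c_1\le c$ on $B$.
\end{enumerate}
Then
\[
m(A)\le b\,\Bigl(\frac{(a+\tau c)_+}{n}\Bigr)^n\,m(B).
\]
\end{thm}

Equality holds in Euclidean space for $f(y)=c|y|^2/2n$ with $c>0$, $a=n$ and
$b=1$.

We first study a single contact point. Let $f\in W^{1,2}_{\rm loc}$ satisfy
$\divv\nabla f\le c_1$ on an open set $U$, with $c_1$ bounded and Borel.

\begin{defn}[Contact]
A locally Lipschitz function $\psi$ has a \emph{contact with $f$ at $y_0\in U$},
with constant $c_2\in\R$, if $\divv\nabla\psi\le c_2$ and $w:=\psi+f\ge0$
a.e.~near $y_0$, and the essential infimum of $w$ on every small neighborhood of
$y_0$ is zero.
\end{defn}

For such a contact and numbers $\lambda,r>0$ we put
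\[
\xi:=\nabla\psi+\nabla f,\qquad e:=\frac{dw(\xi)}{r^2},\qquad
F:=\exp\Bigl(-\frac{w}{2\lambda r^2}\Bigr).
\]
Near $y_0$ we have $\divv\xi\le c_1+c_2$ and $0\le F\le1$. Since
$\xi=DH_y(-df+dw)-DH_y(-df)$, the inequalities \eqref{eq:mono} hold with $q=dw$.

\begin{lem}\label{lem:rough}
Let $0<\delta<1$, and let $\eta$ be a Lipschitz function supported near $y_0$.
For all small $r$ we have
\begin{gather}
\frac{1-\delta}{\lambda}\int\eta^2F^2e\,dm\le
\int\Bigl((c_1+c_2)\eta^2+\frac{\Lambda^3\lambda r^2}{\delta}|d\eta|^2\Bigr)
F^2\,dm,\label{eq:Cacc}\\
\int_{B(y_0,r)}F^2\,dm\ge r^n/C,\label{eq:mass}\\
m\bigl(\{y\in B(y_0,r):|\xi|\le Cr\}\bigr)\ge r^n/C.\label{eq:rough}
\end{gather}
The constant $C$ depends on $\lambda$ and on an upper bound for $c_1+c_2$, but
not otherwise on $f$ and $\psi$.
\end{lem}

\begin{proof}
Test $\divv\xi\le c_1+c_2$ with $\eta^2F^2$. Using $|\xi|^2\le\Lambda^3r^2e$ and
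Young's inequality, we get \eqref{eq:Cacc}. Fact \ref{fact:Sob}(3) applies to
$F$ with $V=-F\xi/(2\lambda r^2)$, and the essential supremum of $F$ on
$B(y_0,r/2)$ is one. This gives \eqref{eq:mass}. By \eqref{eq:Cacc} we have
$\int_{B(y_0,r)}F^2|\xi|^2\,dm\le Cr^{n+2}$. Together with \eqref{eq:mass},
$F\le1$ and Chebyshev's inequality, this proves \eqref{eq:rough}.
\end{proof}

We next give a sharp form of \eqref{eq:rough}. Let $B\subset U$ be a Borel set
on which $df$ is regular a.e. For such $y\in B$, let $g_y$ be the inner product
on $T_y$ dual to $D^2H_y(-df)$. Let $G_y$ be the multiple of
$\exp(-g_y(v,v)/2)$ for which $\int_{T_y}G_y\,dm_y=1$.

\begin{lem}\label{lem:sharp}
Almost every $y_0\in B$ has the following property. If $\psi$ has a contact with
$f$ at $y_0$ with constant $c_2$, and if $\bar c>0$ and
$\bar c\ge c_1(y_0)+c_2$, then
\[
\liminf_{r\to0}\;r^{-n}\int_BG_y(\xi(y)/r)\,dm(y)\ge(n/\bar c)^n .
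\]
\end{lem}

It is important that the exceptional set does not depend on $\psi$.

\begin{proof}
By the theorems of Lusin and Egorov, almost all of $B$ is covered by countably
many compact sets $E\subset B$, each in one chart, with the following
properties. The norm $|\cdot|_y$ and the inner product $g_y$ are continuous on
$E$, and $DH_y$ is differentiable at $-df(y)$ uniformly for $y\in E$. Let
$y_0\in E$ be a density point of $E$ and a Lebesgue point of $c_1$, such that
\eqref{eq:chart} holds at $y_0$ and $\Phi(y_0)$ is a density point of $\Phi(E)$.
After a linear change of the chart, $g_{y_0}$ is the standard inner product,
whose norm we denote by $|\cdot|_0$.

Set $\lambda:=n/\bar c$ and take a sequence $r\to0$ realizing the lower limit.
By means of $\Phi_r$, centered at $y_0$, we regard functions on $E$ as functions
on $\R^n$, extended by zero. On bounded sets, $\Phi_r(E)$ has asymptotically
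full measure, and $r^{-n}m|_E$ becomes $(j(y_0)+o(1))\,dz$ on it. Moreover
$r^{-n}m(B(y_0,Rr)\setminus E)\to0$ for each $R$.

\emph{Step 1.} We claim that, along a subsequence, $F\to F_\infty$ in
$L^2_{\rm loc}(\R^n)$ and $r\,dF\to DF_\infty$ weakly in $L^2_{\rm loc}$.

By \eqref{eq:Cacc}, $\int_{B(y_0,Rr)}r^2|dF|^2\,dm\le C_Rr^n$ for each $R$. Fix
$R$ and let $L>1$. The maximal function of $r|dF|$ exceeds $L$ on a subset of
$B(y_0,Rr)$ of measure at most $C_Rr^n/L^2$. On the image of the rest of
$E\cap B(y_0,Rr)$, the function $F$ is $CL$-Lipschitz by Fact \ref{fact:Sob}(2).
Extend it from there to a $CL$-Lipschitz function $F_L:\R^n\to[0,1]$. By
locality of the differential,
\[
\|F-F_L\|_{L^1}+\|r\,dF-DF_L\|_{L^1}\le C_R/L+o(1)
\]
on the $(R/2)$-ball of $T_{y_0}$. Since $L$ is arbitrary, the Arzel\`a-Ascoli
theorem gives the precompactness of the functions $F$. Integration by parts for
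$F_L$ identifies the weak limit of $r\,dF$. This proves the claim.

\emph{Step 2.} We have $0\le F_\infty\le1$, and $F_\infty\ne0$ by
\eqref{eq:mass}. Hence there are arbitrarily large $R$ with
$\int_{|z|_0<2R}F_\infty^2\le2^{n+1}\int_{|z|_0<R}F_\infty^2$. For any
$\delta\in(0,1)$ we thus find $0\le\eta\in C_0^\infty(\R^n)$ such that
\[
\int\eta^2F_\infty^2\,dz=1,\qquad\int|D\eta|_0^2F_\infty^2\,dz\le\delta^2 .
\]
Apply \eqref{eq:Cacc} to the function equal to $\eta\circ\Phi_r$ near $y_0$ and
zero elsewhere. Its differential has norm at most $C|D\eta|_0\circ\Phi_r/r$. As
$\lambda\bar c=n$, we obtain
\begin{equation}\label{eq:energy}
\limsup_{r\to0}\int\eta^2F^2e\,dz\le n+\theta(\delta).
\end{equation}

Let $\Omega_r$ be the part of $\Phi_r(E)\cap\supp\eta$ where $|dw|\le\sqrt r$.
On the remaining part $e\ge1/(\Lambda r)$, so
$1_{\Omega_r}\eta F\to\eta F_\infty$ in $L^2$ by \eqref{eq:energy}. In
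particular $1_{\Omega_r}\to1$ in measure on $\{\eta F_\infty>0\}$. By the choice
of $E$, uniformly on $\Omega_r$,
\begin{equation}\label{eq:lin}
e=(1+o(1))\,|dw|_0^2/r^2=(1+o(1))\,g_y(\xi,\xi)/r^2 .
\end{equation}
Now $r\,dF=-F\,dw/(2\lambda r)$, and $DF_\infty=0$ a.e.~on $\{F_\infty=0\}$.
Weak lower semi-continuity therefore yields
$4\lambda^2\int\eta^2|DF_\infty|_0^2\,dz\le n+\theta(\delta)$. So
$\varphi:=\eta F_\infty$ satisfies
\[
\int\varphi^2\,dz=1,\qquad
\int|D\varphi|_0^2\,dz\le\frac{n}{4\lambda^2}+\theta(\delta).
\]

\emph{Step 3.} The Euclidean logarithmic Sobolev inequality \cite{We} gives
\[
\int\varphi^2\log\varphi^2\,dz
\le\frac n2\log\Bigl(\frac{2}{\pi n}\int|D\varphi|_0^2\,dz\Bigr)-\frac n2
\le-\frac n2\log(2\pi\lambda^2)-\frac n2+\theta(\delta).
\]
Let $q_r$ be the probability density proportional to $1_{\Omega_r}\eta^2F^2$. It
converges to $\varphi^2$ boundedly and in measure. By Jensen's inequality,
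\[
\log\int_{\Omega_r}\exp\Bigl(-\frac{g_y(\xi,\xi)}{2r^2}\Bigr)dz
\ge-\int q_r\log q_r\,dz-\int q_r\frac{g_y(\xi,\xi)}{2r^2}\,dz .
\]
By \eqref{eq:energy} and \eqref{eq:lin}, the lower limit of the right-hand side
is at least $\frac n2\log(2\pi\lambda^2)-\theta(\delta)$. On $\Omega_r$, the
normalizing factor of $G_y$ tends to $(2\pi)^{-n/2}/j(y_0)$. The lower limit in
the lemma is therefore at least $\lambda^n-\theta(\delta)$. Let $\delta\to0$.
\end{proof}

The covector $df(y)$ may fail to be regular on a set of positive measure. We
remove this difficulty by a random perturbation. The last step of the proof is
the absolute continuity criterion of Bouleau-Hirsch \cite{BH}.

\begin{lem}\label{lem:generic}
Let $f$ be locally Lipschitz, $O$ a bounded open set with $\bar O\ne X$, and
$\delta>0$. There is a bounded function $\phi\in W_0^{1,2}(O)$ such that
$\phi\le0$, the covector $d(f+\phi)$ is regular a.e.~on $O$, and
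\[
\divv\bigl(\nabla(f+\phi)-\nabla f\bigr)\le\delta\quad\text{on $X$.}
\]
\end{lem}

\begin{proof}
Put $W:=W_0^{1,2}(O)$. For $h\in L^2(O)$, let $\phi_h\in W$ minimize the
strictly convex and coercive functional
\[
\phi\longmapsto\int_O\bigl(H_y(df+d\phi)-d\phi(\nabla f)+h\phi\bigr)\,dm .
\]
The field $V:=\nabla(f+\phi_h)-\nabla f$ then satisfies
\begin{equation}\label{eq:EL}
-\int d\eta(V)\,dm=\int h\eta\,dm\qquad\text{for all $\eta\in W$.}
\end{equation}

Suppose that $0\le h\le\delta$. Testing with $(\phi_h)_+$ gives $\phi_h\le0$.
Next let $\eta\ge0$ be any test function on $X$, and test with
$\eta\min\{1,-\phi_h/\epsilon\}$. We have $d\phi_h(V)\ge0$, and $V=0$ a.e.~on
$\{\phi_h=0\}$. Letting $\epsilon\to0$, we get $\divv V\le\delta$ on $X$. Fact
\ref{fact:Sob}(3), applied to $1-\phi_h$ and $-V$, shows that $\phi_h$ is
bounded. It remains to choose $h$.

By \eqref{eq:mono} and \eqref{eq:EL},
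\begin{equation}\label{eq:coercive}
\begin{gathered}
\|\phi_h-\phi_{h'}\|_W\le\Lambda\|h-h'\|_{W^*},\\
-\int(h-h')(\phi_h-\phi_{h'})\,dm\ge\Lambda^{-3}\|h-h'\|_{W^*}^2 .
\end{gathered}
\end{equation}
Take functions $0\le h_i\le2^{-i}\delta$, $i\ge1$, whose span is dense in
$L^2(O)$, and hence in $W^*$. For $\omega\in[0,1]^{\mathbb N}$, with the product
measure, let $\phi^\omega$ be the solution for $h=\sum\omega_ih_i$. It is a
Lipschitz function of any finitely many of the variables. So, for a.e.~$\omega$,
it is differentiable in $(\omega_1,\dots,\omega_J)$ for every $J$. By
\eqref{eq:coercive}, the assignment $h_i\mapsto-\partial_i\phi^\omega$ extends
to a bounded coercive linear operator $W^*\to W$. This operator is onto by the
Lax-Milgram theorem. Thus the functions $\partial_i\phi^\omega$ span a dense
subspace of $W$. Since $W$ contains the coordinates of every chart multiplied by
cut-off functions, the covectors $d(\partial_i\phi^\omega)(y)$ span $T_y^*$ for
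a.e.~$y\in O$.

Fix $J$ and the variables $\omega_i$, $i>J$. By Fubini's theorem, for a.e.~$y$
the map
\[
(\omega_1,\dots,\omega_J)\longmapsto df(y)+d\phi^\omega(y)\in T_y^*
\]
is of class $W^{1,2}$, with partial derivatives $d(\partial_i\phi^\omega)(y)$. A
Sobolev map agrees with $C^1$ maps outside sets of arbitrarily small measure.
Hence, within the set where the derivative has rank $n$, the preimage of the
null set of non-regular covectors is null. For a.e.~$(y,\omega)$ the rank is $n$
when $J$ is large. So $d(f+\phi^\omega)(y)$ is regular for a.e.~$(y,\omega)$,
and almost every $\phi^\omega$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contact}]
Fix $\delta\in(0,1)$ and a number $\bar c>0$ with
$\bar c\ge(a+\delta)/\tau+c+\delta$. It suffices to prove
\begin{equation}\label{eq:goal}
m(A)\le(b+\delta)(\tau\bar c/n)^n\,m(B).
\end{equation}
We divide $B$ into finitely many disjoint $\sigma$-compact sets of small
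diameter, exhaust each by compact sets, and restrict $\Gamma$ accordingly. We
may thus assume that $B\ne X$, and that (2) holds with $a+\delta$ and $b+\delta$
for all $x\in A$ and all $y$ near $B$.

Let $O$ be the $\rho$-neighborhood of $B$, with $\rho$ small, and take $\phi$
from Lemma \ref{lem:generic}. Then $\tilde f:=f+\phi$ satisfies
$\divv\nabla\tilde f\le c_1+\delta$ near $\bar O$. Let $\phi_*(y)$ be the
essential lower limit of $\phi$ at $y$. This function is bounded, lower
semi-continuous, non-positive, and zero outside $\bar O$. Hence, by (1), the
function $\psi_x/\tau+f+\phi_*$ attains its minimum over $X$ in $\bar O$ for
every $x\in A$. Let $\tilde\Gamma\subset A\times\bar O$ be the compact set of
pairs $(x,y)$ for which $y$ is a minimum point. Then $\pr_1\tilde\Gamma=A$. For
$(x,y)\in\tilde\Gamma$, the function $\psi_x/\tau$ minus a constant has a
contact with $\tilde f$ at $y$. Put
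\[
\xi_x(y):=\nabla\psi_x(y)/\tau+\nabla\tilde f(y).
\]

By Lemma \ref{lem:Bishop}, $m(\{x\in A:|\xi_x(y)|\le Cr\})\le C'r^n$ for
a.e.~$y$ near $\bar O$. Let $\Gamma'\subset\tilde\Gamma$ be compact, and
integrate this over the $r$-neighborhood of $\pr_2\Gamma'$. Comparing with
\eqref{eq:rough} by Fubini's theorem and Fatou's lemma, we get
\begin{equation}\label{eq:crude}
m(\pr_1\Gamma')\le C\,m(\pr_2\Gamma'),
\end{equation}
where $C$ is independent of $\rho$. This extends to $\sigma$-compact $\Gamma'$.

Choose a compact set $B'\subset B$ with $m(B\setminus B')<\rho$, consisting of
points at which Lemma \ref{lem:sharp} holds for $\tilde f$. Set
$A':=\pr_1(\tilde\Gamma\cap(A\times B'))$. By Lemma \ref{lem:Bishop}, for
a.e.~$y\in B$,
\[
r^{-n}\int_AG_y(\xi_x(y)/r)\,dm(x)\le(b+\delta)\tau^n .
\]
Integrate this over $y\in B$. Lemma \ref{lem:sharp} and Fatou's lemma give
\[
(n/\bar c)^n\,m(A')\le(b+\delta)\tau^n\,m(B).
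\]
Finally, $m(A\setminus A')\le C\,m(\bar O\setminus B')$ by \eqref{eq:crude}, and
this tends to zero with $\rho$. We have proved \eqref{eq:goal}.
\end{proof}

\section{Equivalence Theorem}\label{sec:CD}

We apply the Contact Inequality twice. A rough divergence bound gives the
uniqueness of transport geodesics, and a sharp one gives \eqref{eq:CDstar}.

For a compact set $Z$ and a continuous function $g$ on $Z$, we set
\[
f_t:=\min_{z\in Z}\bigl(\psi_z/(1-t)+g(z)\bigr),\qquad0\le t<1 .
\]
A geodesic $\gamma:[s,1]\to X$ is \emph{calibrated} if $\gamma_1\in Z$ realizes
the minimum in $f_s(\gamma_s)$. The triangle inequality gives
\begin{equation}\label{eq:HJ}
f_s(x)\le\frac{d(x,y)^2}{2(t-s)}+f_t(y)\qquad(s<t<1),
\end{equation}
with equality if $(x,y)=(\gamma_s,\gamma_t)$ for a calibrated $\gamma$. The same
holds for $t=1$ and $y\in Z$, with $f_1:=g$. Consequently, if $\gamma_s$ lies in
a compact set $W$, then the reverse of $\gamma|_{[s,t]}$ is calibrated for the
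data $(W,-f_s)$, after an affine change of time. We refer to this as
\emph{reversal}.

\begin{lem}\label{lem:noncontr}
Let $0<t_0<t_1<1$, and let $\G$ be a compact set of calibrated geodesics on
$[s,1]$ lying in a fixed bounded set. For $s<t\le t_1$ we have
\begin{equation}\label{eq:fwd}
m(e_s\G)\le(1+C(t-s))\,m(e_t\G).
\end{equation}
If the geodesics are calibrated on $[0,1]$ and $t_0\le s<t\le1$, then
\begin{equation}\label{eq:bwd}
m(e_t\G)\le(1+C(t-s))\,m(e_s\G).
\end{equation}
Here $C$ may depend on $t_0$ and $t_1$.
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:contact} to $f_t$, $\tau=t-s$ and
$\Gamma=(e_s,e_t)(\G)$. By \eqref{eq:HJ} and Lemma \ref{lem:Lap}(2), we can take
$a=n+C\tau$, $b=1+C\tau$ and $c=C$. This proves \eqref{eq:fwd}, and
\eqref{eq:bwd} follows by reversal.
\end{proof}

The overlap argument at time zero in the next proof is that of
Cavalletti-Huesmann \cite{CH}. Inequality \eqref{eq:bwd} takes the place of
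their non-branching assumption.

\begin{lem}\label{lem:unique}
For each $s<1$, almost every point of $X$ is the initial point of exactly one
calibrated geodesic on $[s,1]$.
\end{lem}

\begin{proof}
We may assume that $s=0$. Suppose that the lemma fails. By separability, there
are $T\in(0,1)$, disjoint compact sets $Z^1,Z^2$, and a compact set $A$ with
$m(A)>0$, such that from each point of $A$ calibrated geodesics reach both $Z^1$
and $Z^2$ at time $T$. Replacing $(Z,g)$ by $(Z^1\cup Z^2,f_T)$ and rescaling
time, we may assume that $T=1$.

Let $\G^i$ be the set of calibrated geodesics from $A$ to $Z^i$, and put
$D_t:=e_t\G^1\cap e_t\G^2$. Then $D_0=A$, and $D_{t_1}=\emptyset$ for some
$t_1<1$. For $0\le s<t\le t_1$, set
$E^i:=\{\gamma_t:\gamma\in\G^i,\ \gamma_s\in D_s\}$. By \eqref{eq:fwd},
\[
m(D_t)\ge m(E^1\cap E^2)\ge2(1-C(t-s))\,m(D_s)-m(E^1\cup E^2).
\]
For $s=0$, the set $E^1\cup E^2$ lies in the $Ct$-neighborhood of $A$, whose
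measure tends to $m(A)$. So $m(D_{t_0})>0$ for some $t_0\in(0,t_1)$. For
$s\ge t_0$, inequality \eqref{eq:bwd} gives
$m(E^1\cup E^2)\le(1+C(t-s))\,m(D_s)$, and hence
$m(D_t)\ge(1-3C(t-s))\,m(D_s)$. After finitely many steps we reach
$m(D_{t_1})>0$, a contradiction.
\end{proof}

By Kantorovich duality, an optimal plan with compactly supported marginals is
supported on geodesics calibrated for some $(Z,g)$. If $\mu_0\ll m$, Lemma
\ref{lem:unique} shows that $\gamma_0$ determines $\gamma$ on a set of full
measure. The same follows for any optimal plan with $\mu_0\ll m$, by restricting
it to larger and larger bounded sets. So $X$ is essentially non-branching.

From now on, $\Pi$ is an optimal plan between compactly supported measures
$\mu_0,\mu_1\ll m$, and $f_t$ are its potentials. By \eqref{eq:fwd}, $\mu_t$
vanishes on compact null sets, so $\mu_t=\rho_tm$. By Lemma \ref{lem:unique} and
reversal, each $e_t$ is injective on a Borel set of full $\Pi$-measure, on which
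we may assume $0<\rho_t(\gamma_t)<\infty$. For its compact subsets $\G$ we have
\begin{equation}\label{eq:Jac}
m(e_t\G)=\int_\G u_t^n\,d\Pi,\qquad u_t(\gamma):=\rho_t(\gamma_t)^{-1/n}.
\end{equation}
Lemma \ref{lem:noncontr} then gives $|\log u_t-\log u_s|\le C|t-s|$ a.e., for
any $s,t$ in a fixed compact subinterval of $(0,1)$. We extend $u_t$ from
rational times. For a.e.~$\gamma$ this gives a positive locally Lipschitz
function $u=u_\gamma$ on $(0,1)$, and $u(t)=u_t$ a.e.~for each $t$. The same
lemma gives
\begin{equation}\label{eq:ends}
u_0\le\liminf_{t\to0}u(t),\qquad u_1\le\liminf_{t\to1}u(t).
\end{equation}
For a.e.~$t$, the derivative $u'(t)$ exists for $\Pi$-a.e.~$\gamma$.

\begin{lem}\label{lem:div}
For such $t$ there is a bounded Borel function $c_1$ such that
$\divv\nabla f_t\le c_1$ near $\supp\mu_t$, and
$c_1(\gamma_t)=-n\,u'(t)/u(t)$ for $\Pi$-a.e.~$\gamma$.
\end{lem}

\begin{proof}
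Let $W$ be a compact neighborhood of $\supp\mu_t$, and put
$S_t:=\{\rho_t>0\}$. For a.e.~$y\in W$, let $\Psi_\epsilon(y)$ be the point at
time $t+\epsilon$ of the calibrated geodesic starting from $y$ at time $t$.
Define $J_\epsilon(\gamma_t):=(u(t+\epsilon)/u(t))^n$ on $S_t$, and
$J_\epsilon:=(1+C\epsilon)^{-1}$ on $W\setminus S_t$, with $C$ from
\eqref{eq:fwd}.

By \eqref{eq:Jac}, $\Psi_\epsilon$ pushes $J_\epsilon m|_{S_t}$ forward to
$m|_{S_{t+\epsilon}}$. By \eqref{eq:fwd}, it pushes
$J_\epsilon m|_{W\setminus S_t}$ forward to a measure at most $m$. The latter
measure vanishes on $S_{t+\epsilon}$, because a.e.~point has at most one
preimage under $\Psi_\epsilon$, by Lemma \ref{lem:unique} and reversal. Thus
$(\Psi_\epsilon)_*(J_\epsilon m|_W)\le m$. For a test function $\eta\ge0$
supported in the interior of $W$, this means
\[
\int_W(\eta\circ\Psi_\epsilon-\eta)\,dm
\le\int_W(1-J_\epsilon)\,\eta\circ\Psi_\epsilon\,dm .
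\]
Divide by $\epsilon$ and let $\epsilon\to0$. The left-hand side tends to
$-\int d\eta(\nabla f_t)\,dm$ by Lemma \ref{lem:vel}. The functions
$(1-J_\epsilon)/\epsilon$ converge boundedly a.e., and we take $c_1$ to be their
limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to verify \eqref{eq:CDstar} with $K=(n-1)\kappa$. Take $t$ as in
Lemma \ref{lem:div}, let $0<s<t$, and put $\tau:=t-s$. We apply Theorem
\ref{thm:contact} to $f_t$ and $\Gamma=(e_s,e_t)(\G)$, for compact sets $\G$ on
which $\ell$ and $c_1(\gamma_t)$ have arbitrarily small oscillation. In view of
\eqref{eq:Jac}, we obtain for a.e.~$\gamma$
\[
u(s)\le\beta(\tau\ell)^{1/n}
\Bigl(\frac{\alpha(\tau\ell)}{n}\,u(t)-\tau u'(t)\Bigr).
\]
The positive part is not needed here, since $u(s)>0$. The function
$\sigma(\tau):=\tau\beta(\tau\ell)^{1/n}$ satisfies
$\sigma'/\sigma=\alpha(\tau\ell)/(n\tau)$. So the inequality reads
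\[
u(s)\le\sigma'(t-s)\,u(t)-\sigma(t-s)\,u'(t).
\]
For a.e.~$\gamma$, this holds for a.e.~$t$ and all rational $s\in(0,t)$, and
hence for all $s\in(0,t)$. In other words,
\[
\frac{d}{dt}\,\frac{u(t)}{\sigma(t-s)}\le-\frac{u(s)}{\sigma(t-s)^2}.
\]
Integrating over $t\in[s+\tau,s+2\tau]$, for small $\tau$, gives
\[
\frac{u(s+2\tau)}{\sigma(2\tau)}+u(s)\int_\tau^{2\tau}\frac{dr}{\sigma(r)^2}
\le\frac{u(s+\tau)}{\sigma(\tau)} .
\]
We have $\sigma(\tau)=\tau-k\tau^3/6+O(\tau^5)$ with $k=K\ell^2/n$. Multiplying
by $2\sigma(\tau)$, we find, locally uniformly in $s$,
\[
\bigl(1+k\tau^2/2\bigr)\bigl(u(s+2\tau)+u(s)\bigr)\le2u(s+\tau)+O(\tau^4).
\]
Hence $u''+ku\le0$ on $(0,1)$ in the sense of distributions. The diameter bound
gives $k<\pi^2$. So the comparison principle on $[\epsilon,1-\epsilon]$ and
\eqref{eq:ends} yield \eqref{eq:CDstar}. Fact \ref{fact:CD} now proves the
theorem.
\end{proof}

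\section{Non-equivalence Theorem}\label{sec:counter}

A facet of the unit ball gives an open cone of directions in which every curve
is a geodesic. This freedom was used in \cite{KR} to construct collapsed
examples. We use it to bend geodesics without changing their Jacobian at all.

Let $\|\cdot\|$ be as in Theorem \ref{thm:counter}. In this section $|\cdot|$ is
the Euclidean norm. We choose linear coordinates $(t,x)\in\R\times\R^{n-1}$ in
which the facet lies in $\{t=1\}$ and contains $\{t=1,\ |x|\le1\}$. Then
\begin{equation}\label{eq:facet}
\|(t,x)\|\ge|t|,\qquad\text{with equality if $|x|\le|t|$.}
\end{equation}
Let $R$ be continuous on $[0,1]$, and positive and $C^2$ on $(0,1)$. We consider
the solid of revolution
\[
\Omega_R:=\{(t,x):0\le t\le1,\ |x|\le R(t)\}.
\]
Its Hausdorff measure is a constant multiple of the Lebesgue measure.

\begin{prop}\label{prop:horn}
There is $c=c(n)\in(0,1/2)$ with the following property. Assume that, for all
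$t\in(0,1)$ and $t_0\in[0,1]$,
\begin{equation}\label{eq:R}
|R'(t)|\le c,\qquad(R^2)''(t)\le2c^2,\qquad R(t)-(t-t_0)R'(t)\ge0 .
\end{equation}
Then $\Omega_R$ is a geodesic space and satisfies $\BG(0)$.
\end{prop}

\begin{proof}
Fix $p=(t_0,x_0)\in\Omega_R$. We join $p$ by a geodesic in $\Omega_R$ to each
$q=(t,x)\in\Omega_R$ with $0<t<1$. These points have full measure, and geodesics
to the other points are obtained as limits. Put $Q(t,x):=|x|^2-R(t)^2$.

If $|x-x_0|\ge|t-t_0|/2$, we use the straight segment. It lies in $\Omega_R$,
because $Q$ is convex along it by \eqref{eq:R}.

Now let $|x-x_0|<|t-t_0|/2$. We treat $t>t_0$, the other case being symmetric.
We use the coordinates $(\tau,v)$ given by
\[
t=t_0+\tau,\qquad x=x_0+\tau v,\qquad|v|<1/2 .
\]
Take $\zeta\in C_0^\infty(\{|v|<1/2\})$ equal to one near $\{|v|\le1/4\}$. For
$a\in\R^{n-1}$, define a vector field $W_a$ on $\R^{n-1}$ by
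\[
W_a^i:=\frac1{n-2}\sum_j\partial_j\bigl(\zeta\,(a^iv^j-a^jv^i)\bigr).
\]
This is where $n\ge3$ is needed. The field is divergence free, equals $a$ for
$|v|\le1/4$, and satisfies $|W_a|\le C_n|a|$.

Write $R$ and $R'$ for the values at $t_0+\tau$. We set
\[
a(\tau):=\frac{(|x_0|-R+\tau R')_+}{\tau^2}\,\frac{x_0}{|x_0|},
\]
and $a:=0$ if $x_0=0$. Taylor's formula and \eqref{eq:R} give
\begin{equation}\label{eq:Taylor}
|x_0|^2\le R(t_0)^2\le R^2-2\tau RR'+c^2\tau^2 .
\end{equation}
Since $2R|x_0|\le R^2+|x_0|^2$, it follows that $|a|\le c^2/(2R)$. The bound
$|R'|\le c$ also gives $\tau|a|\le2c$.

Starting from $q$, we solve $dv/d\tau=W_{a(\tau)}(v)$ in the direction of
decreasing $\tau$. The solution stays in $\{|v|<1/2\}$, so the corresponding
curve tends to $p$ as $\tau\to0$. For small $c$ we have
\[
|dx/d\tau|=|v+\tau W_a|\le1/2+2C_nc\le1 .
\]
By \eqref{eq:facet}, the curve is a geodesic parametrized by the arclength
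$\tau$.

We claim that it stays in $\Omega_R$. The set $\{Q=0\}$ is a regular
hypersurface on which $\partial_vQ\ne0$, and the field is Lipschitz in $v$. It
therefore suffices to show that $dQ/d\tau\ge0$ wherever $|x|=R$. At such a
point,
\[
\tau\,\frac{dQ}{d\tau}=2x\cdot(x-x_0+\tau^2W_a)-2\tau RR' .
\]
If $|v|\le1/4$, then $W_a=a$. The last condition in \eqref{eq:R} gives
$|x_0-\tau^2a|\le R-\tau R'$, so the right-hand side is non-negative. If
$|v|\ge1/4$, we use the identity $2x\cdot(x-x_0)=R^2-|x_0|^2+\tau^2|v|^2$ and
\eqref{eq:Taylor}. They give
\[
\tau\,\frac{dQ}{d\tau}\ge\tau^2\Bigl(\frac1{16}-c^2-C_nc^2\Bigr),
\]
which is positive for small $c$. The claim follows.

For $s\in(0,1]$, consider the map sending $q$ to the point of the chosen
geodesic at distance $s\|q-p\|$ from $p$. It preserves the two open cones
$\{|x-x_0|<\pm(t-t_0)/2\}$ and their complement. On the complement it is a
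homothety of ratio $s$. In each cone the Lebesgue measure is
$\tau^{n-1}d\tau\,dv$. There the map sends $\tau$ to $s\tau$ and moves $v$ by a
volume preserving diffeomorphism depending on $\tau$. So the map is injective
and multiplies measure by exactly $s^n$. This is $\BG(0)$.
\end{proof}

Recall that $\CD(K,N)$ implies $\CD(K,\infty)$ on a space of finite measure
\cite{St}. The latter condition provides, between measures of finite entropy
$\Ent(\rho m):=\int\rho\log\rho\,dm$, an optimal plan with
\begin{equation}\label{eq:Ent}
\Ent(\mu_{1/2})\le\frac{\Ent(\mu_0)+\Ent(\mu_1)}2-\frac K8\int\ell^2\,d\Pi .
\end{equation}

\begin{lem}\label{lem:logconc}
If $R$ satisfies \eqref{eq:R} and $\Omega_R$ satisfies $\CD(K,\infty)$, then
$(n-1)(\log R)''\le-K$ on $(0,1)$.
\end{lem}

\begin{proof}
Let $\nu_s$ be the probability measure whose $t$-marginal is uniform on
$[s,s+\epsilon]\subset(0,1)$, and which is uniform on each cross-section of
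$\Omega_R$. Take $\mu_0=\nu_s$ and $\mu_1=\nu_{s+L}$. The map
$(t,x)\mapsto(t+L,xR(t+L)/R(t))$ pushes $\mu_0$ to $\mu_1$, and by
\eqref{eq:facet} it moves every point by the distance $L$. In any coupling, the
increment of $t$ has mean $L$ and is at most the distance. Hence in an optimal
plan a.e.~geodesic has length $L$, and $t$ increases along it with unit speed.

It follows that $\mu_{1/2}$ has the same $t$-marginal as $\nu_{s+L/2}$. By
Jensen's inequality, $\Ent(\mu_{1/2})\ge\Ent(\nu_{s+L/2})$. Insert this in
\eqref{eq:Ent} and let $\epsilon\to0$. We obtain
\[
(n-1)\Bigl(\frac{\log R(s)+\log R(s+L)}2-\log R(s+L/2)\Bigr)\le-\frac{KL^2}8 .
\]
Divide by $L^2$ and let $L\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
For $\epsilon>0$ we take
\[
R(t):=\epsilon\,t\,\exp\Bigl(-\int_0^t\sin^2(2/s)\,ds\Bigr).
\]
On $(0,1)$ we have
\[
(\log R)'=\frac1t-\sin^2\frac2t\in\Bigl[0,\frac1t\Bigr],\qquad
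(\log R)''=\frac{2\sin(4/t)-1}{t^2}.
\]
Thus $0\le R'\le R/t\le\epsilon$, which also gives the last condition in
\eqref{eq:R}. Moreover
\[
(R^2)''=R^2\bigl(2(\log R)''+4((\log R)')^2\bigr)\le6\epsilon^2 .
\]
For $\epsilon\le c/2$, Proposition \ref{prop:horn} shows that
$\Omega:=\Omega_R$ is a non-collapsed space with $\BG(0)$. Since $(\log R)''$ is
unbounded above, Lemma \ref{lem:logconc} excludes $\CD(K,\infty)$ for every $K$.
\end{proof}

\begin{rem}\label{rem:gap}
Proposition \ref{prop:horn} also applies to $R(t)=\epsilon(1+(t-1/2)^2)$ for
small $\epsilon$. Then $\Omega_R$ has diameter one, and $f:=\cos\pi t$ has mean
zero. The strict convexity of $R^{n-1}$ gives
$\int_0^1R^{n-1}\cos2\pi t\,dt>0$, that is,
\[
\int|df|^2\,dm<\pi^2\int f^2\,dm .
\]
So the sharp bound $\lambda_1\ge\pi^2/\mathrm{diam}^2$, which holds for convex
bodies and for closed manifolds with $\mathrm{Ric}\ge0$, fails for non-collapsed
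spaces with $\BG(0)$.
\end{rem}

\end{document}
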